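\documentclass[12pt]{iopart}
\usepackage{iopams}
\def\im{\mathop{\rm Im}\nolimits}
\def\re{\mathop{\rm Re}\nolimits}
\def\res{\mathop{\rm res}\nolimits}
\def\spn{\mathop{\rm span}\nolimits}
\def\R{\mathbf{R}}
\def\C{\mathbf{C}}
\newtheorem{theo}{Theorem}
\newtheorem{defi}{Definition}
\newtheorem{prop}{Proposition}
\begin{document}
\title{Pole-free solutions of the $(p,q)$ string equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We classify the solutions of the string equation $[P,Q]=\rmi$ of the $(p,q)$ minimal models in which $P$ and $Q$ are formally self-adjoint and have no singularities on the real line. No boundary condition is imposed. For coprime $p>q\geq 2$ and arbitrary real couplings there is no such solution if $q$ is even and $p\equiv q+1$ or $-1$ modulo $2q$. In the remaining cases there is exactly one if $q=2$ or $(p,q)=(5,3)$, and there are uncountably many otherwise. In particular, the unitary model $(q+1,q)$ has a pole-free solution if and only if $q$ is odd. We then construct a real one whose asymptotic series is the genus expansion of the model. The first instance is the Ising model coupled to two-dimensional gravity.
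\end{abstract}
\maketitle

\section{Introduction}
The double scaling limit replaces a critical matrix model by a nonlinear differential equation, the string equation. For even Hermitian one-matrix models, \'Alvarez, Mart\'{\i}nez Alonso and Medina~\cite{AMM} made this correspondence explicit: a one-cut critical point of order $m$ leads to the $(m-1)$-th member of the Painlev\'e~I hierarchy. This is the case $(p,q)=(2m-1,2)$ of the equations that Douglas~\cite{DO} attached to the $(p,q)$ minimal models coupled to two-dimensional gravity (see~\cite{DGZ} for a review). Such derivations produce an equation and a divergent series. They do not tell whether the equation has a real solution without poles on the real axis, nor how many such solutions there are. This question has been central to the nonperturbative definition of the models since 1990, and our purpose is to answer it for all $(p,q)$.

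Let $p>q\geq2$ be coprime, put $n=p+q$ and $D=-\rmi\partial_x$, and consider
\begin{equation}\label{PQ}
 Q=D^q+\sum_{j=0}^{q-2}u_j(x)D^j,\qquad P=D^p+\sum_{j=0}^{p-1}v_j(x)D^j .
\end{equation}
\begin{defi}
A pole-free solution of the string equation is a pair~\eref{PQ} with coefficients in $C^\infty(\R)$ such that $P^\dagger=P$, $Q^\dagger=Q$ and $[P,Q]=\rmi$, where $\dagger$ denotes the formal adjoint.
\end{defi}
For $q=2$ the condition on $Q$ says that $u_0$ is real. For odd $n$ the definition includes, after a rescaling, the real $\mathbf{Z}_2$-symmetric solutions considered in physics~\cite{DGZ}. The couplings of the model, including the constants of integration of the equation, are collected in a real polynomial $\theta$ defined in section~2.

Most earlier work concerns $q=2$. Every real solution of the Painlev\'e~I equation has real poles. Br\'ezin, Marinari and Parisi~\cite{BMP} found numerically a pole-free solution for $m=3$, and Moore~\cite{MO} studied it by isomonodromic methods (see also~\cite{FIK}). Kapaev~\cite{KA} proved its uniqueness when the lower coupling vanishes, and Dubrovin~\cite{DU} conjectured existence and uniqueness in the presence of this coupling. Existence was proved by Claeys and Vanlessen~\cite{CV} for $m=3$ and by Claeys~\cite{CL} for all odd $m$.

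Much less is known for $q\geq3$, which is our main concern. Eynard and Zinn-Justin~\cite{EZ} found that the genus expansions of the unitary models $(q+1,q)$ are not Borel summable, as in pure gravity. For the Ising model $(4,3)$, Hayford~\cite{HA} formulated the Riemann-Hilbert (RH) problem and solved it asymptotically for particular Stokes data, and Duits, Hayford and Lee~\cite{DHL} used it to study the critical two-matrix model. We know of no earlier proof of the existence or nonexistence of a pole-free solution for any $q\geq 3$.

We prove that the number of pole-free solutions does not depend on the couplings and is
\begin{itemize}
\item zero, if $q$ is even and $p\equiv q+1$ or $p\equiv-1 \pmod{2q}$;
\item one, if $q=2$ and $p\equiv1\pmod 4$, or if $(p,q)=(5,3)$;
\item uncountable, in all other cases.
\end{itemize}
Thus the unitary series alternates. Pure gravity $(3,2)$ and the tricritical Ising model $(5,4)$ have no pole-free solution. The Ising model $(4,3)$ and every other unitary model with odd $q$ have real pole-free solutions, and we show that they can be chosen with the correct genus expansion.

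The proof goes through a parametrization of all pole-free solutions by Stokes data that satisfy a positivity condition. Section~2 sets up the linear problem. In section~3 we show that the absence of poles forces a growth bound on the coefficients, which makes $Q$ essentially self-adjoint and its Weyl subspaces independent of the spectral parameter. Section~4 deduces the positivity condition and proves, by a vanishing lemma in the tradition of~\cite{ZH,DK,CV}, that it is also sufficient. The counting is done in section~5. Section~6 is devoted to the unitary models, and some open questions are collected in section~7.

\section{The string equation}
In this section we write the string equation as a polynomial differential system and introduce its linear problem and its couplings. It is convenient to allow $[P,Q]=\rmi\hbar$ with $\hbar\geq0$. We assign weight $q-j+l$ to $D^lu_j$, weight $p-j+l$ to $D^lv_j$ and weight $n$ to $\hbar$. Let $z=(z_\alpha)$ be the vector of all the $D^lu_j$ and $D^lv_j$ of weight $w_\alpha<n$.
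\begin{prop}
If $[P,Q]=\rmi\hbar$, each $z_\alpha'$ is a universal polynomial in $(z,\hbar)$, homogeneous of weight $w_\alpha+1$. In particular the coefficients of $P$ and $Q$ are real analytic.
\end{prop}
\emph{Proof.} The coefficient of $D^{n-2}$ in $[P,Q]$ is $-qDv_{p-1}$, so $v_{p-1}$ is constant. For $0\leq l\leq n-3$ apply $D^l$ to the equation given by the coefficient of $D^l$. The result has weight $n$. Its nonlinear terms involve only $z$, and its linear part is the coefficient of $k^l$ in
\[
 \fl\big((k+1)^p-k^p\big)\sum_{j\leq q-2}k^jD^{p+j}u_j-\big((k+1)^q-k^q\big)\sum_{j\leq p-2}k^jD^{q+j}v_j .
\]
The two polynomials in parentheses have no common root, since $1+1/k$ would be both a $p$-th and a $q$-th root of unity. Their Sylvester matrix is therefore invertible, and we can solve for all the derivatives of weight $n$.\hfill$\square$

\subsection{The linear problem}
Let $E_\lambda=\ker(Q-\lambda)$. The jet $\Psi=(\psi,D\psi,\ldots,D^{q-1}\psi)^T$ of $\psi\in E_\lambda$ satisfies $D\Psi=U\Psi$, where $U$ is the companion matrix. Dividing each $D^aP$ on the right by $Q-\lambda$ we write the jet of $P\psi$ as $A(x,\lambda)\Psi$. If $\lambda$ has weight $q$, the entry $A_{ab}$ $(0\leq a,b<q)$ has weight $p+a-b<n$, so it is a polynomial in $(z,\lambda)$. Giving weight $p$ to $\mu$ we have
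\begin{equation}\label{char}
 \det(\mu-A)=\mu^q-\lambda^p+\sum_{aq+bp<pq}h_{ab}(z)\lambda^a\mu^b,
\end{equation}
where $h_{ab}$ has weight $pq-aq-bp$.

For $\hbar=1$ the operators $Q-\lambda$ and $P+\rmi\partial_\lambda$ commute. Hence the solutions of
\begin{equation}\label{lax}
 Q\psi=\lambda\psi,\qquad P\psi=-\rmi\partial_\lambda\psi
\end{equation}
are entire in $\lambda$ and form a $q$-dimensional space $V$. The compatibility condition is $DA=[U,A]-\rmi\partial_\lambda U$. It shows that $-\partial_x\det(\mu-A)$ is the $(0,q-1)$ entry of the adjugate of $\mu-A$, which has weight $pq+1-n$. Therefore, if $h$ is a coefficient in~\eref{char} of weight $w$,
\begin{equation}\label{slow}
 h' \mbox{ is a polynomial in $z$ of weight } w+1-n,
\end{equation}
and $h'=0$ if this weight is negative.

For a differential operator $B$, let $\langle f,g\rangle_B$ be the unique sesquilinear differential expression with $(Bf)\bar g-f\,\overline{B^\dagger g}=D\langle f,g\rangle_B$. It is linear in $B$, vanishes if $B$ has order zero, and satisfies
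\begin{equation}\label{prod}
 \langle f,g\rangle_{BC}=\langle Cf,g\rangle_B+\langle f,B^\dagger g\rangle_C .
\end{equation}
From now on $P$ and $Q$ are formally self-adjoint and $\langle f,g\rangle=\langle f,g\rangle_Q$. At each $x$ this is a Hermitian form in the jets, equal to $\sum_{a+b=q-1}D^af\,\overline{D^bg}$ plus terms with $a+b<q-1$. So it is nondegenerate, of signature $(q_+,q_-)=(\lceil q/2\rceil,\lfloor q/2\rfloor)$. It is independent of $x$ for $f\in E_\lambda$ and $g\in E_{\bar\lambda}$. For such $f$ and $g$, \eref{prod} applied to $PQ$ and $QP$ gives
\begin{equation}\label{sym}
 \langle Pf,g\rangle=\langle f,Pg\rangle .
\end{equation}
For $\hbar=1$ it follows that
\begin{equation}
 H(\psi,\chi)=\langle\psi(\cdot,\lambda),\chi(\cdot,\bar\lambda)\rangle
\end{equation}
is also independent of $\lambda$. It is a nondegenerate Hermitian form on $V$.

\subsection{The couplings}
Put $\lambda=k^q$. The equation $Q\psi=\lambda\psi$ has a formal solution $\rme^{\rmi kx}(1+\Or(1/k))$, and every formal solution of the form $\rme^{\rmi kx}$ times a Laurent series in $1/k$ is an $x$-independent multiple of it. Thus $P+\rmi\partial_\lambda$ multiplies it by a series $c(k)=k^p+\cdots$. The factor $\exp(\rmi\int c\,\rmd\lambda)$ turns it into a formal solution of~\eref{lax},
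\begin{equation}\label{formal}
 \fl \hat\psi=k^\rho\rme^{\rmi\theta(k)+\rmi kx}s(x,k),\qquad s=1+\sum_{j\geq1}s_j(x)k^{-j},\qquad \theta(k)=\frac qn k^n+\sum_{j=1}^{n-1}t_jk^j .
\end{equation}
The $q$ values of $k$ give a formal fundamental system. The logarithmic $\lambda$-derivative of its Wronskian is the polynomial $\rmi\,{\rm tr}A$, which forces $\rho=(1-q)/2$. By the Hukuhara-Turrittin theorem~\cite{WA}, every direction lies in an open sector in which $V$ has a basis $(\psi_k)$ such that, for all $a\geq 0$,
\begin{equation}\label{true}
 D^a\psi_k(0,\lambda)\sim D^a\hat\psi(0,k),\qquad \lambda\to\infty .
\end{equation}
For $k>0$ we get $H(\psi_k,\psi_k)=q|\rme^{\rmi\theta(k)}|^2(1+o(1))$, so the $t_j$ are real. They are the couplings, and we call $\theta$ the \emph{phase} of the solution. In terms of the pseudodifferential operator $S=1+\sum s_jD^{-j}$, equations~\eref{lax} for $\hat\psi$ take the familiar form~\cite{SC}
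\begin{equation}\label{dress}
 Q=SD^qS^{-1},\qquad P=\frac1q\,S\big(x+\theta'(D)-\rmi\rho D^{-1}\big)D^{1-q}S^{-1}.
\end{equation}

\section{Growth of pole-free solutions}
Since we impose no boundary conditions, we have to derive the behaviour at infinity from the absence of poles. We use the scheme that obtains a priori bounds from a Liouville theorem by rescaling (see~\cite{PQS}), and then apply Weyl's theory to $Q$.

\subsection{A Liouville theorem}
Commuting pairs with $P^q=Q^p$ were studied by Burchnall and Chaundy~\cite{BC}. We need to know that the nontrivial self-adjoint ones have real poles.
\begin{prop}
Let the operators~\eref{PQ} be formally self-adjoint with smooth coefficients on $\R$. If $[P,Q]=0$ and $\det(\mu-A(0,\lambda))=\mu^q-\lambda^p$, then $Q=D^q$ and $P=D^p$.
\end{prop}
\emph{Proof.} Let $\hat\psi=\rme^{\rmi kx}(1+\Or(1/k))$ be a formal solution of $Q\hat\psi=k^q\hat\psi$. Then $P\hat\psi=c(k)\hat\psi$ with $c=k^p+\cdots$ and $c^q=k^{pq}$, so $c=k^p$. This is a simple eigenvalue of $A(0,k^q)$. Hence there is a series $\gamma(k)=k^N+\cdots$, $N\geq0$, such that the jet of $\gamma\hat\psi$ at $x=0$ is a vector of polynomials without common zeros. Let $\psi(\cdot,k)\in E_{k^q}$ have this jet. It is entire in $k$, is not identically zero for any $k$, and satisfies $P\psi=k^p\psi$.

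The Taylor series at $x=0$ of $\psi$ and $\gamma\hat\psi$ coincide. By analyticity in $x$, the function $\rme^{-\rmi kx}\psi$ is then a monic polynomial of degree $N$ in $k$. So $\psi=T\rme^{\rmi kx}$, where $T$ is a monic operator of order $N$ with smooth coefficients on $\R$, and $QT=TD^q$. It follows that $T^\dagger T$ commutes with $D^q$, and hence that $T^\dagger T=\beta(D)$ for a real monic polynomial $\beta$ of degree $2N$. Applying~\eref{prod} to $QT=TD^q$ we find
\[
 \langle\psi(\cdot,k),\psi(\cdot,\bar k)\rangle=qk^{q-1}\beta(k).
\]
For $k\neq0$ the left-hand side is not zero: the pairing of $E_\lambda$ with $E_{\bar\lambda}$ is nondegenerate, and by~\eref{sym} $\psi(\cdot,k)$ is orthogonal to the other $q-1$ eigenvectors of $P$ in $E_{\bar\lambda}$. Thus $\beta=k^{2N}$, and $\|Tf\|=\|D^Nf\|$ in $L^2(\R)$ for $f\in C_c^\infty$. Suppose $N\geq1$, take $f=\chi(x/L)$ with $\chi=1$ near $0$, and let $L\to\infty$. We obtain $\psi(\cdot,0)=T1=0$, a contradiction. So $T=1$.\hfill$\square$

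\subsection{The a priori bound}
\begin{prop}
For a pole-free solution, every $D^lu_j$ or $D^lv_j$ of weight $w$ is $\Or(|x|^{w\delta})$ as $x\to\pm\infty$, where $\delta=1/(n-1)$.
\end{prop}
\emph{Proof.} Let $K(x)$ be the maximum of $1$ and the numbers $|z_\alpha(x)|^{1/w_\alpha}$. Let $M(x)$ be the maximum of $1$ and the numbers $|h(x)|^{1/w}$, where $h$ runs over the coefficients $h_{ab}$ and $w$ is the weight of $h$. We claim that $K\leq CM$.

If not, $K(x_\nu)/M(x_\nu)\to\infty$ along a sequence. Let $y_\nu$ maximize $(1-|y-x_\nu|)K(y)$ on $|y-x_\nu|\leq1$, and put $R=K(y_\nu)$ and $d=1-|y_\nu-x_\nu|$. Then $dR\geq K(x_\nu)\to\infty$. Moreover $K\leq R$ between $x_\nu$ and $y_\nu$, and $K\leq2R$ on $|y-y_\nu|\leq d/2$. By~\eref{slow},
\[
 R^{-w}|h(y_\nu)|\leq (M(x_\nu)/R)^w+CR^{1-n}\to0 .
\]
The functions $R^{-w_\alpha}z_\alpha(y_\nu+\xi/R)$ are uniformly bounded on $|\xi|\leq dR/2$ and solve the string equation with $\hbar=R^{-n}$. By proposition~1 a subsequence converges in $C^\infty_{\rm loc}(\R)$. The limit satisfies the hypotheses of proposition~2 but has $\max_\alpha|z_\alpha(0)|=1$. This contradiction proves the claim.

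Now~\eref{slow} gives $|h'|\leq CM^{w+1-n}$. Therefore the locally Lipschitz function $M^{n-1}$ has a bounded derivative, and $K\leq CM=\Or(|x|^\delta)$. Proposition~1 extends the bound to all higher derivatives.\hfill$\square$

\subsection{The Weyl subspaces}
\begin{prop}
For a pole-free solution there is a decomposition $V=W_+\oplus W_-$ with $\dim W_\pm=q_\pm$ such that $\pm\langle\psi(\cdot,\lambda),\psi(\cdot,\lambda)\rangle(x)\geq0$ for all $\psi\in W_\pm$, $x\in\R$ and $\im\lambda>0$.
\end{prop}
\emph{Proof.} Fix $\im\lambda>0$ and let $E^\pm_\lambda$ consist of the elements of $E_\lambda$ that are square integrable at $\pm\infty$. For $\psi\in E_\lambda$ the function $b=\langle\psi,\psi\rangle$ satisfies $b'=-2\im\lambda\,|\psi|^2$.

Let $x$ be large and $L=x^{-\delta}$. By proposition~3, the equation $Q\psi=\lambda\psi$ has uniformly bounded coefficients when $[x-L,x]$ is rescaled to unit length. Hence
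\begin{equation}\label{loc}
 |D^a\psi(x)|^2\leq CL^{-2a-1}\int_{x-L}^x|\psi|^2,\qquad 0\leq a<q .
\end{equation}
Choose points $x_j\to\infty$ with $x_j-x_{j-1}=L_j=x_j^{-\delta}$. Then~\eref{loc} and proposition~3 give
\[
 L_j^q|b(x_j)|\leq C\big(b(x_{j-1})-b(x_j)\big).
\]
The sums $\sum_{i\leq j}L_i^q$ grow like $x_j^{1-\delta(q-1)}$, and the exponent is positive. If $\psi\in E_\lambda^+$, then $b$ has a finite limit at $+\infty$, and summing the inequality shows that this limit is zero. Thus $b\geq0$ and $b(x_j)\leq b(x_{j-1})/(1+L_j^q/C)$. So $b$ decays faster than any power of $x$. By~\eref{loc} and the equation, so do $\psi$ and all its derivatives. Likewise the elements of $E_\lambda^-$ decay rapidly at $-\infty$ and have $b\leq0$. In particular $E_\lambda\cap L^2(\R)=0$. The same holds for $\im\lambda<0$, so $Q$ is essentially self-adjoint on $C_c^\infty(\R)$.

For each $X$ there is a $q_+$-dimensional subspace of $E_\lambda$ on which $b(X)\geq0$, and therefore $b\geq0$ on $(-\infty,X]$. A limit point of these subspaces as $X\to\infty$ lies in $E_\lambda^+$. Arguing similarly at $-\infty$ we get $\dim E_\lambda^\pm=q_\pm$ and $E_\lambda=E_\lambda^+\oplus E^-_\lambda$.

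It remains to show that $W_\pm=\{\psi\in V:\psi(\cdot,\lambda)\in E^\pm_\lambda\}$ does not depend on $\lambda$. Let $\phi_a$ be a basis of $E^+_{\lambda_0}$, and let $\chi$ be a smooth function equal to $0$ near $-\infty$ and to $1$ on $[0,\infty)$. The functions $(Q-\lambda)^{-1}(Q-\lambda_0)(\chi\phi_a)$ are holomorphic in $\lambda$ with values in $L^2(\R)$. For $\lambda$ near $\lambda_0$ they agree on $x>0$ with a basis $\phi_a(\cdot,\lambda)$ of $E_\lambda^+$. Now $(P+\rmi\partial_\lambda)\phi_a$ belongs to $E_\lambda$, and by the rapid decay it belongs to $L^2(0,\infty)$. Hence it is a combination of the $\phi_b$ with holomorphic coefficients. Solving a linear differential system in $\lambda$ we obtain $q_+$ independent solutions of~\eref{lax} that stay in $E_\lambda^+$. So $W_+$ is locally constant, and the proof for $W_-$ is the same.\hfill$\square$

\section{Pole-free solutions and positive Stokes structures}
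We now parametrize the pole-free solutions by their Stokes data. We describe these data by flags, following Deligne (see~\cite{BO}).

\subsection{Stokes structures}
The \emph{roots} at a direction $\varphi\in\R/2\pi\mathbf{Z}$ are the $q$ values of $k=\lambda^{1/q}$ for $\arg\lambda=\varphi$, followed continuously when $\varphi$ varies in an arc. We write $k\prec k'$ if $\im k^n>\im k'^n$, so that $\rme^{\rmi\theta(k)}$ is exponentially smaller than $\rme^{\rmi\theta(k')}$. Two distinct roots \emph{tie} if $\im k^n=\im k'^n$, and $\varphi$ is \emph{generic} if there are no ties.

Since $n$ and $q$ are coprime, the numbers $k^n$ form a regular $q$-gon. Therefore all but finitely many directions are generic, no three roots tie together, and tied roots exchange their order as $\varphi$ passes the tie. Increasing $\varphi$ by $\pi q/n$ reverses the order. At $\varphi=0$ and $\varphi=\pi$ ties occur only for even $q$, and only between $k$ and $-\bar k$. For $0<\varphi<\pi$ we denote by $\epsilon_k$ the sign of $\im k$. There are $q_\pm$ roots with $\epsilon_k=\pm$.

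At a generic direction, a basis $(\psi_k)$ indexed by the roots defines the complete flag of subspaces $\spn\{\psi_{k'}:k'\preceq k\}$.
\begin{defi}
A Stokes structure is a $q$-dimensional complex space $V$ with a complete flag $F(\varphi)=(F_d(\varphi))$, $\dim F_d=d$, for each generic $\varphi$, such that every direction lies in an open arc on which all the flags are defined by a single basis. Such a basis is called adapted.
\end{defi}
\begin{defi}
A Stokes structure is positive if there are a nondegenerate Hermitian form $H$ and a decomposition $V=W_+\oplus W_-$ such that
\begin{itemize}
\item[(a)] $F_d(-\varphi)=F_{q-d}(\varphi)^\perp$ with respect to $H$;
\item[(b)] $\pm H$ is positive semidefinite on $W_\pm$;
\item[(c)] for each generic $\varphi\in(0,\pi)$ the flag $F(\varphi)$ is defined by a split basis, that is, a basis with $\psi_k\in W_{\epsilon_k}$.
\end{itemize}
\end{defi}
An isomorphism of Stokes structures is a linear bijection that matches the flags.

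Two bases adapted on the same open arc differ by a triangular matrix, whose off-diagonal entries involve only pairs that are strictly ordered on the whole arc. Hence the lines $\C\psi_k$, taken modulo lower vectors, form a local system of rank one on the circle of $\arg k$. A flat section on its universal cover selects the \emph{normalized} bases, whose transition matrices have unit diagonal. The section is unique up to a constant. The exterior product of a normalized basis does not depend on the arc, while a full turn of $\lambda$ permutes the roots cyclically. So the local system has monodromy $(-1)^{q-1}$, the same as $k^\rho$.

In a positive structure let $J=\pm1$ on $W_\pm$. If $(\psi_k)$ is adapted near $\varphi_0\in[0,\pi]$, condition (c) gives
\begin{equation}\label{J}
 J\psi_k=\epsilon_k\psi_k+\sum_{k'}J_{k'k}\psi_{k'},
\end{equation}
where the sum is over the roots with $k'\prec k$ for all generic $\varphi\in(0,\pi)$ near $\varphi_0$. For $0<\varphi_0<\pi$ this excludes tied pairs, and the vectors $(1+\epsilon_kJ)\psi_k$ form a basis that is both adapted and split.

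The bases~\eref{true} define a Stokes structure on the space of solutions of~\eref{lax}, the flags being given by the rate of growth along rays. We call it the Stokes structure of $(P,Q)$.
\begin{theo}
For every real phase $\theta$, taking the Stokes structure is a bijection from the pole-free solutions with phase $\theta$ onto the isomorphism classes of positive Stokes structures.
\end{theo}
The proof occupies the rest of this section.

\subsection{The direct problem}
Let $(P,Q)$ be pole-free, and take $H$ from section~2 and $W_\pm$ from proposition~4. Let $\psi_k$ belong to a basis~\eref{true} at $\varphi$, and let $\chi_{\bar k'}$ belong to one at $-\varphi$. Then $H(\psi_k,\chi_{\bar k'})=\Or(|\rme^{\rmi\theta(k)-\rmi\theta(k')}|)$, so this constant vanishes if $k\prec k'$. This is (a). Property (b) follows from proposition~4 by letting $\im\lambda\to0$.

For (c), fix a generic $\varphi\in(0,\pi)$. If $\psi$ equals $\psi_k$ plus lower vectors, then
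\[
 \langle\psi,\psi\rangle(0)=|k^\rho\rme^{\rmi\theta(k)}|^2\,\frac{\im\lambda}{\im k}\,(1+o(1))
\]
along the ray. So the leading root of a nonzero vector of $W_\pm$ has $\epsilon_k=\pm$. A subspace of dimension $q_\pm$ has exactly $q_\pm$ different leading roots. Hence every root $k$ is the leading root of a vector of $W_{\epsilon_k}$, which is (c).

\subsection{Wave functions and the vanishing lemma}
Conversely, fix a positive Stokes structure, a normalization and a real phase $\theta$, and put $\theta_x(k)=\theta(k)+xk$. A \emph{wave function} at $x$ with \emph{symbol} $f\in\C((1/k))$ is an entire function $\Phi:\C\to V^*$ such that
\begin{equation}\label{wave}
 \Phi(\lambda)\psi_k\sim k^\rho\rme^{\rmi\theta_x(k)}f(k),\qquad\lambda\to\infty,
\end{equation}
for all normalized bases, uniformly on closed subarcs. By triangularity it suffices to check this for one covering of the circle.

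On the arc of a normalized basis define $Z_0(\lambda):V\to\C^q$ by
\[
 Z_0\psi_k=k^\rho\rme^{\rmi\theta_x(k)}(1,k,\ldots,k^{q-1})^T .
\]
Cover the circle by consecutive arcs and choose a ray in each overlap. Near these rays the ratios of consecutive maps $Z_0$ are exponentially close to the identity, locally uniformly in $x\in\C$. The small-norm theorem for RH problems~\cite{DE}, applied to the parts $|\lambda|>R$ of the rays with $R$ large, gives a sectionally holomorphic matrix $Y\sim I+\sum_{l\geq1}Y_l\lambda^{-l}$ such that $Z=YZ_0$ is holomorphic and invertible for large $|\lambda|$. It depends holomorphically on $x$. The $a$-th row of $Z$ satisfies~\eref{wave} with $f_a=k^a+\Or(1/k)$, for $0\leq a<q$.

It follows that the wave functions are the products $y(\lambda)Z(\lambda)$ that extend to entire functions, where $y$ is a row vector meromorphic at $\infty$. The symbol is $f=\sum_a y_a(k^q)f_a(k)$. The degrees of these terms are distinct modulo $q$. Hence $f=0$ only if $y=0$, and $f=\Or(1/k)$ if and only if $y=\Or(1/\lambda)$.

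For real $x$, two wave functions $\Phi$, $\tilde\Phi$ and a linear map $B$ of $V$, define
\begin{equation}
 G_B(\lambda)=\sum_k\big(\Phi(\lambda)B\psi_k\big)\,\overline{\tilde\Phi(\bar\lambda)\psi_k^*},\qquad H(\psi_{k'},\psi_k^*)=\delta_{kk'}.
\end{equation}
This function does not depend on the basis $(\psi_k)$ and is entire. If $(\psi_k)$ is normalized, then by (a) the dual basis is adapted on the conjugate arc, with $\psi_k^*$ attached to $\bar k$. The dual bases again have transition matrices with unit diagonal, so they are normalized up to one common constant. Hence there is $c\neq0$ such that the matrix entry $B_{k'k}$ contributes to $G_B$ a term asymptotic to
\begin{equation}\label{term}
 c\,B_{k'k}\,k^\rho k'^\rho\,\rme^{\rmi\theta_x(k')-\rmi\theta_x(k)}f(k')\overline{\tilde f(\bar k)} .
\end{equation}
\begin{prop}
For real $x$, a wave function with symbol $f=\Or(1/k)$ is zero.
\end{prop}
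\emph{Proof.} Take $\tilde\Phi=\Phi$ and $B=J$. For real $\lambda$ write $\Phi(\lambda)=H(\cdot,w_++w_-)$ with $w_\pm\in W_\pm$. Then
\[
 \re G_J=\re H(w_+-w_-,w_++w_-)=H(w_+,w_+)-H(w_-,w_-)\geq0 .
\]

We claim that $G_J=\Or(|\lambda|^{-1-1/q})$ in the closed upper half-plane. The diagonal terms~\eref{term} have this size. By~\eref{J} the other terms are exponentially small near $\varphi_0$, unless $\varphi_0\in\{0,\pi\}$ and $k'=-\bar k$ ties with $k$ there. Tied roots are adjacent in the order, so $J^2=1$ gives $(\epsilon_k+\epsilon_{k'})J_{k'k}=0$. If $k$ is not real at $\varphi_0$ then $\epsilon_k=\epsilon_{k'}$, and the term is absent. Otherwise $\varphi_0=0$, $n$ is odd, and $k'=-k$ is close to the positive axis with $\im k'\geq0$. Since $\theta_x$ is real and $\theta_x'\sim qk^{n-1}$, we have $\im\theta_x(k')\geq0\geq\im\theta_x(k)$ for large $|k|$. The exponential in~\eref{term} is then bounded by one, and the claim follows.

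By Cauchy's theorem $\int_\R G_J\,\rmd\lambda=0$, so $\re G_J=0$ on $\R$. Reflection and Liouville's theorem give $G_J=0$. Suppose that $f\neq 0$ has leading term $\gamma k^{-N}$. On a ray in the upper half-plane the leading term of $G_J$ is
\[
 c|\gamma|^2\lambda^{-1}\sum_k\epsilon_kk^{1-2N}=c|\gamma|^2\lambda^{-1}k_0^{1-2N}\Big(\sum_{j=0}^{q_+-1}\omega^j-\sum_{j=q_+}^{q-1}\omega^j\Big),
\]
where $k_0$ is the principal root and $\omega=\rme^{2\pi\rmi(1-2N)/q}$. If $\omega=1$, then $q$ is odd and the bracket equals $1$. Otherwise the bracket equals $2(1-\omega^{q_+})/(1-\omega)$. This is not zero, because $\omega^{q_+}=-1$ for even $q$ and $\omega^{2q_+}=\omega$ for odd $q$. This contradicts $G_J=0$. Hence $f=0$ and $\Phi=0$.\hfill$\square$

\subsection{The inverse problem}
On a large circle, let $\Pi$ be the projection on the negative powers of $\lambda$. The Toeplitz operator $y\mapsto\Pi(yZ)$ on the range of $\Pi$ in $L^2$ is Fredholm, and its index is, up to sign, the winding number of $\det Z$~\cite{BS}. This number is zero, because $\det Y\to1$ and $\det Z_0$ is a constant times the exponential of the polynomial $\rmi\sum_k\theta_x(k)$ in $\lambda$. By proposition~5 the operator is injective for real $x$, and therefore invertible. Consequently there is a unique $y=(1,0,\ldots,0)+\Or(1/\lambda)$ with $\Pi(yZ)=0$. That is, for every real $x$ there is a unique wave function $\Phi(x,\cdot)$ with symbol $s(x,k)=1+\Or(1/k)$. It is holomorphic in $x$ near $\R$, and its expansions can be differentiated.

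The function $D^a\Phi$ is a wave function with symbol $(D+k)^as=k^a+\cdots$. By proposition~5, every wave function is a finite linear combination of these. Applying this to $\lambda\Phi$ and $-\rmi\partial_\lambda\Phi$ we obtain differential operators $Q$ and $P$, with smooth coefficients on $\R$, such that $\Phi$ solves~\eref{lax}. They are given by~\eref{dress}. Hence they have the form~\eref{PQ} and satisfy $[P,Q]=\rmi$.

To prove self-adjointness, form $G_B$ with $B=1$ and the wave functions $D^a\Phi$ and $\Phi$. By~\eref{term} it has polynomial growth, so it is a polynomial. The vanishing of the coefficient of $\lambda^{-1}$ in its expansion reads
\[
 0=\res_k\big((D+k)^as\big)(x,k)\,\overline{s(x,\bar k)}=\res_D\big(D^aSS^\dagger\big),\qquad a\geq0 .
\]
The second equality is the usual residue identity of KP theory, and follows by expanding both sides. Hence $SS^\dagger=1$. The operator $(x+\theta'(D)-\rmi\rho D^{-1})D^{1-q}$ is formally self-adjoint because $2\rho=1-q$. So $(P,Q)$ is a pole-free solution. By construction it has phase $\theta$ and the given Stokes structure.

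Finally, let two pole-free solutions have the same phase and isomorphic Stokes structures. Identify the structures and their normalizations, and let $s$ and $\tilde s$ be the series in~\eref{formal}. By~\eref{true}, the functional $\psi\mapsto D^a\psi(0,\lambda)$ of the first solution is a wave function at $x=0$ with symbol $((D+k)^as)(0,k)$, and similarly for the second. If $D^bs=D^b\tilde s$ at $x=0$ for $b<a$, the difference of these two wave functions has symbol $D^a(s-\tilde s)(0,k)=\Or(1/k)$, so it vanishes. Thus $s$ and $\tilde s$ have the same Taylor series. By~\eref{dress} and analyticity the solutions coincide. This proves theorem~1.\hfill$\square$

\section{The number of pole-free solutions}
Theorem~1 reduces our problem to linear algebra. In this section we carry out the count and apply it to the Painlev\'e~I hierarchy.
\begin{theo}
Let $p>q\geq2$ be coprime and let $\theta$ be any real phase. If
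\begin{equation}\label{obs}
 q\mbox{ is even}\quad\mbox{and}\quad p\equiv q+1\ \mbox{ or }\ p\equiv-1\pmod{2q},
\end{equation}
there is no pole-free solution with phase $\theta$. If~\eref{obs} does not hold, there is exactly one when $q=2$ or $(p,q)=(5,3)$, and there are uncountably many in all other cases.
\end{theo}
We prove the theorem in the next three subsections.

\subsection{The obstruction}
Let $q=2r$. We first show that~\eref{obs} holds if and only if
\begin{equation}\label{obs2}
 \mbox{at $\varphi=\pi$, every root with $\im k>0$ has $\im k^n>0$.}
\end{equation}
This condition says that $\sin\vartheta,\sin3\vartheta,\ldots,\sin(q-1)\vartheta$ are positive, where $\vartheta=n\pi/q$. It requires $0<\vartheta<\pi$ modulo $2\pi$, and it is unchanged by $\vartheta\to\pi-\vartheta$. For $0<\vartheta\leq\pi/2$ the steps $2\vartheta$ cannot jump over $[\pi,2\pi]$, so the condition means $(q-1)\vartheta<\pi$, that is, $\vartheta=\pi/q$. Hence~\eref{obs2} is equivalent to $n\equiv1$ or $n\equiv q-1\pmod{2q}$, which is~\eref{obs}.

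Now consider any positive Stokes structure with $q=2r$. At $\varphi=0$ the only roots with $\im k^n=0$ are the real roots $\pm k_0$. So $F_{r-1}$ and $F_{r+1}=F_{r-1}^\perp$ are the same on both sides of $0$, while $F_r(0\pm)=F_{r-1}+\C\psi_{\pm k_0}$ in an adapted basis. The last two spaces are distinct and each is the orthogonal complement of the other, so $F_r(0+)$ is not isotropic. By (c) it is spanned by $F_{r-1}$ and a vector of $W_+$. Therefore $W_+$ is not isotropic.

At $\varphi=\pi$ no root has $\im k^n=0$. So $F_r$ is the same on both sides of $\pi$, and it is isotropic by (a). If~\eref{obs2} holds then $F_r=W_+$ by (c), a contradiction.

\subsection{Construction of positive structures}
Assume that~\eref{obs} does not hold, and write $q=2r$ or $q=2r+1$. Let $V$ have the basis $a_{\pm1},\ldots,a_{\pm r}$, together with $a_0$ if $q$ is odd. Put
\begin{equation}\label{model}
 \eqalign{H(a_j,a_l)=\delta_{j,-l},\qquad W_-=\spn(a_{-1},\ldots,a_{-r}),\cr
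 W_+=\cases{\spn(a_0,a_1,\ldots,a_r)& for odd $q$,\\ \spn(a_1,\ldots,a_{r-1},a_r+a_{-r})& for even $q$.\\}}
\end{equation}
Then (b) holds. Near $\varphi=0$ and $\varphi=\pi$ we define the flags by bases in which $H(\psi_k,\psi_{k'})=0$ unless $k'=\bar k$. Such flags satisfy (a).

For odd $q$, at both directions, we attach $a_0$ to the real root, $a_1,\ldots,a_r$ to the roots with $\im k>0$, and $a_{-1},\ldots,a_{-r}$ to their conjugates. The real root has $\epsilon_k=+$ in both cases, so these bases are split.

For even $q$ and $\varphi=0$ we attach $a_r\pm a_{-r}$ to $\pm k_0$, and the $a_{\pm j}$ with $j<r$ to the other roots as before. For small $\varphi>0$ we have $k_0\prec-k_0$. Replacing $a_r-a_{-r}$ by $a_{-r}$ therefore gives a split basis with the same flag. For even $q$ and $\varphi=\pi$ we attach $a_1,\ldots,a_r$ to the roots with $\im k>0$ and the $a_{-j}$ to their conjugates. Since~\eref{obs2} fails, we can attach $a_r$ to a root with $\bar k\prec k$. Replacing $a_r$ by $a_r+a_{-r}$ again gives a split basis with the same flag.

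It remains to join the two ends. Let $\alpha>0$ be small and $\varphi_j=\alpha+j\pi q/n$. Since $p>q$ we have $\varphi_2<\pi-\alpha$. On $[\varphi_2,\pi-\alpha]$ we keep the split basis found near $\pi$. At a given generic direction, the flag of a split basis is equivalent to a pair of complete flags, one in $W_+$ and one in $W_-$. Choose the pair at $\varphi_1$ opposite to the pairs at $\varphi_0$ and at $\varphi_2$, which is an open dense condition. The order of the roots is reversed between $\varphi_j$ and $\varphi_{j+1}$, so opposite pairs at these directions are defined by a common split basis. We use it on $[\varphi_j,\varphi_{j+1}]$ for $j=0,1$. In the lower half-plane we define the flags by (a), and the dual bases are adapted there. This is a positive Stokes structure.

\subsection{Uniqueness and non-uniqueness}
Let $q=2$. By (a) and (c), a positive structure is determined by $H$ and the two lines $W_\pm=\C w_\pm$. By section~5.1, $H(w_+,w_+)>0$ and the isotropic line $F_1(\pi)$ is $W_-$. Rescaling $w_\pm$ we get $H(w_+,w_+)=H(w_+,w_-)=1$, so there is only one class.

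Let $q=3$. Now $W_-$ is a line, and $F(\varphi)$ for $0<\varphi<\pi$ is determined by the line $\ell(\varphi)\subset W_+$ attached to the lower of the two roots with $\epsilon_k=+$. Since adapted split bases exist, this line is constant between the ties of these two roots and changes at each tie. Conversely, any sequence of lines in which consecutive lines are distinct has adapted split bases. The ties are given by $n(\varphi+\pi)/3\in\pi/2+\pi\mathbf{Z}$. Their number is the number of points of $\frac12+\mathbf{Z}$ in $(n/3,2n/3)$, which is two for $p=5$ and at least three for $p=4$ and $p\geq7$.

For $(p,q)=(5,3)$ the lowest root at $\varphi=0$ has $\epsilon_k=-$. So $W_-=\C a_{-1}$ is isotropic, and the first line is $\C a_0=W_+\cap W_-^\perp$. At $\varphi=\pi$ the two lowest roots have $\epsilon_k=+$. So the last line $\C a_1$ is isotropic and $a_1^\perp=W_+$. It follows that $H(a_1,a_{-1})\neq0$, that $a_{-1},a_0,a_1$ is a basis, and that $H(a_0,a_0)>0$. After rescaling we have~\eref{model}. The only intermediate line is spanned by $a_0+\gamma a_1$ with $\gamma\neq0$. The substitution $a_1\to\gamma a_1$, $a_{-1}\to a_{-1}/\bar\gamma$ makes $\gamma=1$. Again there is only one class.

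In the other cases we fix~\eref{model} and the flags near $0$ and $\pi$, and consider the following families of ways to join them.
\begin{itemize}
\item For $q\geq5$ we vary the pair of flags at $\varphi_1$. The real dimension is $2r^2$ for odd $q$ and $2r(r-1)$ for even $q$.
\item For $q=4$ we have $p\geq9$, so $\varphi_3<\pi-\alpha$. We keep the last basis only on $[\varphi_3,\pi-\alpha]$ and vary the pairs at $\varphi_1$ and $\varphi_2$, with consecutive pairs opposite. The dimension is $8$.
\item For $q=3$ and $p\neq5$ we vary the intermediate lines. The dimension is at least $4$.
\end{itemize}
In each member, $F(\varphi_0)$ and $F(\varphi_1)$ are opposite and are defined by a common split basis. They determine the lines of this basis, and hence $W_\pm$. An automorphism of a member is diagonal in this basis and acts on the local system of rank one by a constant, so it is a scalar.

An isomorphism between two members therefore preserves $W_\pm$ and $F(\varphi_0)$. It pulls $H$ back to a form that satisfies (a) for the first member. This form differs from $H$ by an automorphism, hence by a scalar, which is positive by (b). After rescaling, the isomorphism belongs to the group $\mathcal{G}$ of isometries of $H$ that preserve $W_\pm$ and $F(\varphi_0)$.

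For odd $q$, an element of $\mathcal{G}$ is determined by its triangular restriction to $W_-$ and by a phase on $\C a_0=W_+\cap W_-^\perp$, because $W_+^\perp=\spn(a_1,\ldots,a_r)$ is dual to $W_-$. For even $q$, the space $W_-$ is dual to $W_+$, so the element is determined by its triangular restriction to $W_+$. One eigenvalue of this restriction has modulus one, since $H$ has rank one on $W_+$. Modulo scalars, $\mathcal{G}$ thus has real dimension at most $r(r+1)$ for odd $q$ and at most $r(r+1)-2$ for even $q$. In every case this is less than the dimension of the family. Each isomorphism class has measure zero in the family, so there are uncountably many classes. This proves theorem~2.\hfill$\square$

\subsection{The Painlev\'e~I hierarchy}
Let $Q=D^2+u$, and let $R_l(u)=\res Q^{l-1/2}$ be the Gel'fand-Dikii polynomials. The Painlev\'e~I hierarchy with couplings is
\begin{equation}\label{PI}
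 \sum_{l=0}^mc_lR_l(u)+x=0,\qquad c_l\in\R,\quad c_m\neq0,\quad m\geq2 .
\end{equation}
A real rescaling makes $c_m=2$. If $u$ is a real solution, then $P=\frac12\sum_{l\geq1}c_l(Q^{l-1/2})_+$ is formally self-adjoint and $[P,Q]=\rmi$. Comparing differential parts and residues in~\eref{dress}, we see that these are exactly the solutions with phase $\theta=\sum_l c_lk^{2l+1}/(2l+1)$. Here $p=2m-1$. By theorem~2, \eref{PI} has no real solution smooth on $\R$ for even $m$, and exactly one for odd $m$. The latter is therefore the solution of~\cite{CV,CL}, as conjectured in~\cite{DU} for $m=3$. Up to real rescalings, \eref{PI} includes the one-cut equations of~\cite{AMM}.

\section{Unitary models}
For $p=q+1$, condition~\eref{obs} holds exactly when $q$ is even. In this section $q=2r+1$ is odd, $n=2q+1$ and $\theta=qk^n/n$. We show that a pole-free solution can be chosen real and with the perturbative expansion of the model.

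\subsection{Pole-free solutions with the genus expansion}
Define the Chebyshev-type polynomial $\Lambda(\kappa)=\sum_j\Lambda_j\kappa^j$ by $\Lambda(2\sinh\tau)=2\sinh q\tau$.
\begin{theo}
There is a pole-free solution with $\bar P=P$ and $\bar Q=-Q$ whose coefficients have complete asymptotic expansions
\begin{equation}\label{genus}
 u_j\sim\eta^{q-j}\Big(\Lambda_j+\sum_{l\geq1}c_{jl}\,\eta^{-nl}\Big),\qquad x=(q+1)\eta^{2q}\to+\infty .
\end{equation}
\end{theo}
The symmetry means that $P$ and $\rmi Q$ have real coefficients as operators in $\partial_x$. The leading term of~\eref{genus} is the planar solution of the unitary model, and the formal solution~\eref{genus} is its genus expansion~\cite{DGZ,EZ}.

\smallskip\noindent
\emph{Proof.} We choose a positive Stokes structure suited to the Deift-Zhou steepest descent method~\cite{DK,DE}. Put $N=\eta^n$, $\lambda=\eta^q\zeta$ and
\[
 \kappa=2\sinh\tau,\qquad\zeta=\Lambda(\kappa),\qquad g=2q\Big(\frac{\sinh n\tau}n+\sinh\tau\Big).
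\]
The function $g$ is a polynomial in $\kappa$. Solving $\zeta=\rme^{q\tau}-\rme^{-q\tau}$ for large $\rme^\tau$, and differentiating at fixed $\lambda$, we find
\begin{equation}\label{gf}
 \eta\kappa=k+\Or(1/k),\qquad Ng=\theta_x(k)+\Or(1/k),\qquad\partial_x(Ng)=\eta\kappa .
\end{equation}

Cut the $\zeta$ plane along $\pm\rmi[2,\infty)$ and take $|\im\tau|<\pi/2q$. The $q$ sheets are $\tau_l=(-1)^l\tau+\rmi\pi l/q$ with $|l|\leq r$, and we write $\kappa_l$ and $g_l$ for the corresponding values. For $\im\zeta>0$ we have $\im\kappa_l>0$ exactly when $l\geq0$. On the real axis
\begin{equation}\label{s1}
 \im g_l=2q\sin\frac{\pi l}q\,\Big(\frac{\cosh n\tau}n+\cosh\tau\Big)
\end{equation}
is strictly increasing in $l$. At $\zeta=2\rmi$ the sheets meet in the $r$ pairs $(l,l+1)$ with $l$ even. For these pairs
\begin{equation}\label{s2}
 \fl g_{l+1}-g_l=4\rmi q\cos\frac{\pi(2l+1)}{2q}\,\Delta(\sigma),\qquad\Delta(\sigma)=\sin\sigma-\frac{\sin n\sigma}n,\qquad\sigma=\frac\pi{2q}+\rmi\tau .
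\end{equation}
The cosine is positive, and $\Delta$ vanishes at $2\rmi$ like $(\zeta-2\rmi)^{3/2}$. On the segment $[0,2\rmi)$ we have $0<\sigma\leq\pi/2q$ and $\Delta>0$. For $\sigma=a+\rmi b$,
\[
 \re\Delta=\sin a\cosh b-\frac1n\sin na\cosh nb .
\]
If $0<a\leq\pi/2n$, this is negative exactly when $|b|$ exceeds a continuous function of $a$ that tends to zero with $a$. Hence there are curves $\Gamma_1$ and $\Gamma_2$ from $2\rmi$ to $\infty$, in the first and second quadrants, on which $\re\Delta<0$. We let them leave $2\rmi$ along the paths of steepest descent and end along $a=\pi/2n$. With the segment they divide the upper half-plane into a right, a top and a left region.

Take $V$, $H$ and $W_\pm$ as in~\eref{model}, and fix a nonreal number $\gamma$. For each pair $(l,l+1)$ put $e_l=a_l+\gamma a_{l+1}$ and $e_l'=a_l+\bar\gamma a_{l+1}$. We attach $(e_l,a_{l+1})$ to the sheets $(l,l+1)$ in the right region, and $(e_l',a_{l+1})$ in the left region. In the top region we attach $e_l$ and $e'_l$ to the continuations of sheet $l$ from the right and from the left respectively. The unpaired sheet $l$ carries $a_l$ in all three regions. These bases are split. In the conjugate regions we use the dual bases.

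On both sides of the real axis the bases define the flag $\spn(a_r)\subset\spn(a_r,a_{r-1})\subset\cdots$. Across the segment only the vector of sheet $l$ changes, by a multiple of the vector of sheet $l+1$. Across $\Gamma_1$ and $\Gamma_2$ only the vector of sheet $l+1$ changes, up to a factor, by a multiple of the vector of sheet $l$. By~\eref{s1}, \eref{s2} and conjugation, every transition is therefore triangular, and adds to a vector only vectors of sheets with strictly larger $\im g$. In particular the bases define a positive Stokes structure at infinity. Let $(P,Q)$ be the solution given by theorem~1.

The pair $(\bar P,-\bar Q)$ is also a pole-free solution, and its linear problem is solved by the functions $\overline{\psi(x,-\bar\lambda)}$ with $\psi\in V$. So its phase is $-\theta(-k)=\theta(k)$, and its flag at $\varphi$ is the conjugate of $F(\pi-\varphi)$. Complex conjugation in the basis $(a_l)$ maps $F(\pi-\varphi)$ to $F(\varphi)$. The two Stokes structures are thus isomorphic, and theorem~1 gives $\bar P=P$ and $\bar Q=-Q$.

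We turn to the asymptotics. The diagonal parts of the transitions define a local system of rank one on the $\kappa$ plane minus the zeros of $\Lambda'$. Its monodromy around each zero is $-1$, by the exterior product argument of section~4.1 applied to the plane of the corresponding pair. Hence we can rescale the vector $\psi_\kappa$ attached to each branch $\kappa$ so that the maps
\[
 Z_0\psi_\kappa=\Lambda'(\kappa)^{-1/2}\rme^{\rmi Ng(\kappa)}(1,\kappa,\ldots,\kappa^{q-1})^T
\]
have jumps coming only from the off-diagonal parts. Outside small discs around $\pm2\rmi$ these jumps are $I+\Or(\rme^{-cN(1+|\zeta|)})$ with $c>0$.

In the disc around $2\rmi$ the transitions decouple into the planes $\spn(a_l,a_{l+1})$. Put $\frac43\xi^{3/2}=-\rmi N(g_{l+1}-g_l)$, and identify the plane with the solution space of Airy's equation in $\xi$, in such a way that $a_{l+1}$, $e_l$ and $e_l'$ are recessive along the segment, $\Gamma_1$ and $\Gamma_2$ respectively. This is possible because the three lines are distinct. The transitions are then those of the standard Airy parametrix~\cite{DK,DE}. It replaces $Z_0$ in the disc by a holomorphic invertible map, with a jump on the circle that is $I+\Or(1/N)$ and has a complete expansion in $1/N$. The disc around $-2\rmi$ is treated in the same way.

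For large $N$ the small-norm theorem gives $Y\sim I+\sum_{l\geq1} Y_l(N)\zeta^{-l}$ such that $YZ_0$ is entire. Each $Y_l$ is $\Or(1/N)$ and has a complete expansion in $1/N$. The estimates remain valid for $N$ in a narrow complex sector, so the expansions can be differentiated. By~\eref{gf} and proposition~5, the first row of $YZ_0$ is a multiple of the wave function $\Phi$ of section~4.4. Therefore
\[
 \hat\psi=q^{1/2}\eta^\rho\,\Lambda'(\kappa)^{-1/2}\rme^{\rmi Ng}\big(1+\Or(1/N)\big),\qquad D\hat\psi/\hat\psi=\eta\big(\kappa+\Or(1/N)\big),
\]
where each coefficient of the Laurent series in $\kappa$ has a complete expansion in $1/N$. Substituting into $Q\hat\psi=\eta^q\Lambda(\kappa)\hat\psi$ and comparing powers of $\kappa$ we obtain~\eref{genus}.\hfill$\square$

\subsection{The Ising model}
For $q=3$ the conditions $Q^\dagger=Q$ and $\bar Q=-Q$ mean that $Q=D^3+\frac32(wD+D\circ w)$ with $w$ real. Here $P=(Q^{4/3})_+$, and the string equation is the equation of the critical Ising model coupled to gravity~\cite{BDKS,DGZ}, which in our normalization reads
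\begin{equation}\label{ising}
 \frac16w_{xxxx}-3ww_{xx}-\frac32w_x^2+4w^3=x .
\end{equation}
The structure used in theorem~3 is given by the lines of $a_1$, $a_0+\gamma a_1$, $a_0+\bar\gamma a_1$ and $a_1$, in this order. The group $\mathcal{G}$ of section~5.3 preserves $\C a_0$ and $\C a_1$, so $\gamma/\bar\gamma$ is an invariant of the isomorphism class. Hence~\eref{ising} has uncountably many real solutions without poles on $\R$ that have the genus expansion $w\sim(x/4)^{1/3}+\cdots$ as $x\to+\infty$.

\section{Concluding remarks}
We have parametrized the self-adjoint pole-free solutions of all the $(p,q)$ string equations by positive Stokes structures, and determined when there are none, one or infinitely many. The real poles of pure gravity are thus not a general feature of unitary matter. In the unitary series they are forced exactly when $q$ is even.

Several questions remain. For $q\geq3$ we have not shown that any of these solutions is the double scaling limit of a convergent matrix integral, and for the solutions of theorem~3 we know nothing at $-\infty$ beyond proposition~3. Reality conditions that break self-adjointness, such as a real magnetic field in the Ising model, are outside our theorems. Finally, one may expect a similar classification for matrix-valued operators, which would include the Painlev\'e~II hierarchy of the two-cut models in~\cite{AMM}.

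\end{document}
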